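\documentclass[12pt]{article}

\usepackage{amsmath, amssymb, amsfonts}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\G}{{\cal G}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bK}{{\bf K}}
\newcommand{\bJ}{{\bf J}}
\newcommand{\bX}{{\bf X}}
\newcommand{\bY}{{\bf Y}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bk}{{\bf k}}
\newcommand{\ba}{{\bf a}}
\newcommand{\di}{{\rm d}}
\newcommand{\diam}{\mathop{\rm diam}\nolimits}
\newcommand{\gap}{\mathop{\rm gap}\nolimits}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}

\begin{document}

\baselineskip=20pt

\begin{center}
{\Large ON WICK SERIES CONVERGENT TO INTERACTING ALMOST LOCAL FIELDS
IN FOUR DIMENSIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.3cm}

\begin{center}
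{\large Abstract}
\end{center}

\bigskip
A Hermitian scalar field with a nontrivial $S$-matrix is constructed
in four-dimensional space-time. It satisfies all Wightman axioms
except locality and is PCT-invariant. Its commutator decreases in
spacelike directions faster than $\exp(-|x|^\gamma)$ for every
$\gamma<1$, whereas for tempered fields a bound with $\gamma>1$ is
known to imply strict locality. The two-particle phase shifts can be
prescribed. The proof is nonperturbative and uses induction on the
particle number, with a parallel transport along the Newton--Wigner
connection at each step.

\section{Introduction}

In this paper we construct series
\begin{equation}
\sum_{k=0}^\infty\int F_k(p_0,\ldots,p_k;p'_1,\ldots,p'_k)\,
a^*(p_0)\ldots a^*(p_k)\,a(p'_1)\ldots a(p'_k)\,\di p\,\di p'
\label{1}
\end{equation}
in the creation and annihilation operators of a massive scalar
particle which define interacting relativistic fields in four
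dimensions. The basic question of nonlocal field theory is whether
interaction becomes possible there once locality is weakened and the
other Wightman axioms~\cite{SW} are kept. Smirnov and
Soloviev~\cite{SS} proved that the nonlocal sums of Wick power series
of a generalized free field commute asymptotically. These sums,
however, lie in the extended Borchers class of the initial field and
share its trivial $S$-matrix~\cite{S1}. The known four-dimensional
local fields do not scatter either, see~\cite{Su}. The constructions
that do give scattering lack some other property. The metric is
indefinite in~\cite{AG}, and unitarity of the form factor
models~\cite{E} is established in perturbation theory. The fields
of~\cite{BW} are weakly local, which gives no decrease of
commutators, and the deformed fields of~\cite{GL} commute only when
they are attached to opposite wedges, see also~\cite{S2}. To our
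knowledge, no interacting four-dimensional model was known even for
Haag's condition of almost locality, that is, for the rapid decrease
of the truncated functions on which collision theory
rests~\cite{H,Ru}.

We shall give such models. They are tempered and Poincar\'e
covariant, and they have a positive metric, a unique vacuum, an
isolated mass shell and PCT symmetry. Their commutators decrease
faster than $\exp(-|x|^\gamma)$ for all $\gamma<1$, and finitely many
phase shifts can be chosen freely in a Gevrey class (Theorem~2). No
small parameter is involved. We do not reach asymptotic commutativity
in the sense of~\cite{SS}, which demands a decrease faster than every
linear exponential. For tempered fields the range of exponents is
optimal up to its endpoint, unless one solves the existence problem
of local field theory itself. Indeed, Borchers and
Pohlmeyer~\cite{BP} showed that a bound of order $\exp(-|x|^\gamma)$
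with $\gamma>1$, imposed on the commutator functions at Jost points,
implies strict locality.

The closest earlier work is the relativistic quantum mechanics of
directly interacting particles. We take from Bakamjian and
Thomas~\cite{BT} the insertion of the interaction into the mass
operator. From Sokolov~\cite{So} and Coester and Polyzou~\cite{CP} we
take the plan of restoring Poincar\'e invariance by $n$-body forces,
for one $n$ after another. That theory relies on the wave operators
of the subsystems, expresses cluster separability by strong limits,
and provides no field operator. The ingredients added here are a
correction procedure that needs no scattering theory, a bound on the
propagation in relative rapidity which reduces all estimates to
compact sets, and the construction of a covariant field.

\section{Regular kernels and their cluster decomposition}

We put the particle mass equal to $1$ and write
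$\omega(\bp)=\sqrt{1+\bp^2}$. A smooth function is called {\it
regular} if, for every $s>1$, it satisfies $|\partial^\alpha f|\leq
C^{|\alpha|+1}\alpha!^s$ on every compact set, with $C$ depending on
$s$ and on the set. Real analytic functions are regular. Regularity
is preserved by products, composition, differentiation and
integration over compact sets, and regular partitions of unity exist
by the Denjoy--Carleman theorem~\cite[Ch.~1]{Ho}. We denote by $\G$
the space of regular functions of compact support. Let
$x=i\partial/\partial p$ and let $\|\cdot\|$ be the $L^2$-norm. For a
fixed support, the topology of $\G$ is given by either of the
families of norms
$$
\|\psi\|_s=\sup_k k^{-sk}\max_{|\alpha|\leq k}\|x^\alpha\psi\|\quad(s>1),
\qquad \|\exp(|x|^\gamma)\psi\|\quad(\gamma<1).
$$
The second family shows that membership in $\G$ can be checked
separately in two groups of variables. Hence, if two bounded
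operators act continuously on $\G$, so does their tensor product. A
family $\psi_t$, $t\in\R$, of regular functions is {\it tame} if,
after multiplication by any element of $\G$, each of its Sobolev
norms grows polynomially in $t$ and each norm $\|\cdot\|_s$ is
$O(\exp|t|^\gamma)$ for some $\gamma<1$. A bounded operator $A$ is
{\it regular} if its iterated commutators with the $x_j$ satisfy
$\|{\rm ad}_x^\alpha A\|\leq C_s^{|\alpha|+1}\alpha!^s$ for all
$s>1$.

{\bf Lemma 1.} {\it Let $s'>s>1$.

{\rm (i)} If $A$ is regular and symmetric, then
$\|e^{itA}\psi\|_{s'}\leq C\exp(C|t|^{1/s})\|\psi\|_s$, and the norm
of $e^{itA}$ in each Sobolev space is polynomially bounded.

{\rm (ii)} Let $Y(t)=A_0(t)+\sum_jA_j(t)x_j$ be symmetric, with
coefficients that are regular uniformly and continuously in
$t\in[0,1]$. Then the equation $\dot\psi=iY\psi$ has a unitary
propagator which preserves all Sobolev spaces, and
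$\|\psi(t)\|_{s'}\leq C\|\psi(0)\|_s$.}

{\bf Proof.} Let $t\geq0$ and $u_k=\max_{|\alpha|\leq
k}\|x^\alpha\psi(t)\|$. We commute $x^\alpha$ with the generator. The
term without commutators does not change the norm. Since
$\binom kj j!^s\leq k^{1+s(j-1)}$, the other terms give
$$
u_k(t)\leq u_k(0)+C\int_0^t\sum_{j=1}^kC^jk^{1+s(j-1)}u_{k-j+e}(t')\,\di t',
$$
where $C\geq1$, $e=0$ in case (i) and $e=1$ in case (ii). This yields
the Sobolev estimates, and with them the existence of the propagator,
by the usual energy method for symmetric hyperbolic
equations~\cite{K}. Induction on $k$, with Gronwall's inequality in
case (ii), gives respectively
$$
u_k\leq\|\psi(0)\|_s\,(2C^2)^k(k^s+t)^k,\qquad
u_k\leq\|\psi(0)\|_s\,(2Ce^{2C^2t}k^s)^k.
$$
It remains to use $t^k\leq k^{sk}\exp(st^{1/s})$ and to absorb the
factors of the form ${\rm const}^k$ by passing from $s$ to $s'$.
This proves the lemma.

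Consider now $n$ labelled particles with momenta
$p=(\bp_1,\ldots,\bp_n)$ and total momentum $\bP$. For partitions
$a,b$ of $\{1,\ldots,n\}$, we write $a\leq b$ if $a$ refines $b$. The
finest partition is denoted by $\bot$ and the one-block partition by
$\top$. Let $N_a\subset\R^{3n}$ be the subspace on which the momenta
in every block of $a$ add up to zero. We denote by $\fA^a$ the space
of operators
\begin{equation}
(A\psi)(p)=\int_{N_a}k(p,q)\,\psi(p-q)\,\di q
\label{2}
\end{equation}
with $k$ regular and properly supported. The latter means that, on
$\supp k$, the point $p$ is bounded if and only if $p-q$ is. These
operators preserve $\G$ and commute with the total momentum of each
block. If $k$ has compact support, then $A$ is regular. From
$N_a+N_b=N_{a\vee b}$ we get $\fA^a\fA^b\subset\fA^{a\vee b}$. Let
$\fP^a$ be the space of polynomials in $x$ with coefficients in
$\fA^a$. Since $[x_j,\fA^a]\subset\fA^a$, the sums $\fA=\sum_a\fA^a$
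and $\fP=\sum_a\fP^a$ are $*$-algebras. The sums are direct. Indeed,
the kernels in $\fP^a$ are derivatives of the delta function on
$\{p-p'\in N_a\}$ with smooth coefficients, so the term with a
maximal $a$ in a vanishing sum vanishes on a dense subset of that
space, hence identically. For $A=\sum_aA^a$ we put
$$
A_b=\sum_{a\leq b}A^a.
$$
The map $A\to A_b$ is a $*$-homomorphism. The elements of $\fP^\top$
are called {\it connected}. An operator $A$ is connected if and only
if $A_b=0$ for all two-block partitions $b$. An element of $\fP^\top$
that commutes with $\bP$ belongs to $\fA^\top$.

We call a symmetric $A\in\fA$ {\it confining} if for every compact
set $Q$ there is a compact set $Q'$ such that $\supp\psi\subset Q$
implies $\supp(A_b)^j\psi\subset Q'$ for all $j$ and all $b$,
including $b=\top$.

{\bf Lemma 2.} {\it A confining operator $A$ is essentially
self-adjoint on $\G$, and the vectors supported in a given compact
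set belong to a spectral subspace on which $A$ is bounded. Moreover,
$e^{itA}\in\fA$, with tame kernels. For every regular function $f$,
we have $f(A,\bP)\in\fA$ and $f(A,\bP)_b=f(A_b,\bP)$.}

{\bf Proof.} On vectors supported in $Q$, the powers of $A_b$
coincide with those of the bounded operator $\chi A_b\chi$, where
$\chi\in\G$ is real and equals $1$ near $Q'$. This proves the first
assertion and reduces the others to the case of compactly supported
kernels. Define $R^a(t)$ recursively by $\sum_{c\leq
a}R^c(t)=e^{itA_a}$. Then $R^\bot$ is multiplication by a tame
function, and for $a\neq\bot$ we have
$$
\dot R^a=iA_aR^a+i\sum_{c<a,\ b\vee c=a}A^bR^c,\qquad R^a(0)=0.
$$
By induction on $a$, the sum on the right belongs to $\fA^a$ and has
a tame kernel of compact support. We regard such a kernel as a
function of $p$ and of the component of $p'=p-q$ along $N_a$. As
$A_a$ commutes with the block momenta, left multiplication by $A_a$
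acts on the variable $p$ alone. Duhamel's formula and Lemma~1(i) now
show that $R^a(t)\in\fA^a$ with a tame kernel. In the last assertion
we may cut $f$ off to an element of $\G$. Its Fourier transform then
decreases faster than every $\exp(-|t|^\gamma)$, $\gamma<1$, and can
be integrated against tame families. This completes the proof.

Only the values of $f$ on the joint spectrum of $(A,\bP)$ matter. The
lemma therefore applies to all functions analytic near this spectrum.

\section{Representations of finite range in rapidity}

We identify $\bp\in\R^3$ with a point of the mass hyperboloid $\Hy$.
The hyperbolic distance $d$ on $\Hy$ is the relative rapidity. For a
configuration $p$ and a two-block partition $b$, let $\diam p$ be the
largest of the distances $d(\bp_i,\bp_j)$, and let $\gap_bp$ be the
smallest of them with $i,j$ in different blocks. Both functions are
Lorentz invariant, and
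\begin{equation}
\gap_bp\leq r\ \mbox{ for all } b\quad\Longrightarrow\quad
\diam p\leq(n-1)r.
\label{3}
\end{equation}
Let $M_0(p)$ be the free invariant mass. The center-of-mass velocity
$\bP/M_0$ is a point of $\Hy$ within $\diam p$ of every $\bp_i$. We
also have
\begin{equation}
n\leq M_0\leq ne^{\diam p},\qquad d(\bP/M,\bP/M')\leq|\ln(M/M')|
\label{4}
\end{equation}
for any $M,M'>0$. Thus the configurations with bounded $\diam p$ and
bounded $\bP$ form a bounded set. The {\it width} of a kernel in the
variables $(p,p')$ is the supremum, over its support, of the diameter
of the set of all $\bp_i,\bp'_j$. By (\ref{4}), a kernel that
conserves $\bP$ has finite width as soon as $\diam p$ and $\diam p'$
are bounded on its support.

We denote the Poincar\'e generators by $H,\bP,\bJ,\bK$, with
$[K_j,P_k]=i\delta_{jk}H$, and write $\Theta$ for complex conjugation
of the wave functions.

{\bf Definition 1.} A finite or infinite sequence $U_1,U_2,\ldots$ of
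unitary representations of the restricted Poincar\'e group on the
spaces $L^2(\R^{3k})$ is {\it admissible} if $U_1$ is the free scalar
representation and the following conditions hold.

(a) $U_k$ commutes with permutations, and its restriction to the
Euclidean group is the free one. The operators $U_k(g)$ act on $\G$
continuously, and smoothly in $g$. Furthermore,
$\Theta U_k(a,\Lambda)\Theta=U_k(-a,\Lambda)$.

(b) $H_k=\sum_CH^C$ and $\bK_k=\sum_C\bK^C$, where $C$ runs over the
nonempty subsets of $\{1,\ldots,k\}$. Here $H^C$ and $\bK^C$ are
copies, acting on the particles in $C$, of fixed $|C|$-particle
operators $H^{(|C|)}\in\fA^\top$ and $\bK^{(|C|)}\in\fP^\top$ of
finite width, the latter being of first order in $x$.

(c) There is a constant $\rho_k$, independent of $(a,\Lambda)$ and
$\psi$, such that $\supp U_k(a,\Lambda)\psi$ lies within the distance
$\rho_k$ of $\Lambda\supp\psi$. The distance between configurations
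is $\max_id(\bp_i,\bp'_i)$.

(d) The energy is positive, and the mass is at least $2$ for
$k\geq2$.

Let $U_1,\ldots,U_{n-1}$ be admissible and let
$\rho=\max_{k<n}\rho_k$. For $b\neq\top$, let $U_b$ be the tensor
product of these representations over the blocks of $b$, and let
$H_b,\bK_b$ be its generators. By (c), $H_b$ is confining, and every
function of $(H_b,\bP)$ displaces supports by at most $\rho$. For a
two-block partition $b$, we use the term {\it $b$-operator} for a
polynomial in the generators of $U_b$ and in regular functions of
$(H_b,\bP)$. Such an operator belongs to $\fP$ by Lemma~2. On $\G$ it
is a strong limit of linear combinations of the $U_b(g)$, and so (c)
implies the following property.

(P) {\it A $b$-operator changes the values of $\diam$ and $\gap_b$ on
the support of a function by at most $2\rho$. The same holds for
every element of the von Neumann algebra generated by $U_b$.}

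{\bf Definition 2.} An operator $A\in\fP$ is a {\it lift} if there is
an $r$ with the following property. For every two-block partition
$b$, the operator $A_b$ is a $b$-operator, and the ranges of $A-A_b$
and of its adjoint consist of functions supported in
$\{\gap_b\leq r\}$.

{\bf Lemma 3.} {\it {\rm (i)} The lifts form a $*$-algebra.

{\rm (ii)} Connected operators of finite width are lifts. Two lifts
with the same $A_b$ for all two-block partitions $b$ differ by such
an operator.

{\rm (iii)} Let $A\in\fA$ be a symmetric lift such that each of these
$A_b$ is a regular function of $(H_b,\bP)$. Then $A$ is confining,
and $f(A,\bP)$ is a lift for every regular $f$.}

{\bf Proof.} Assertion (i) follows from (P) and the identity
$AB-A_bB_b=(A-A_b)B+A_b(B-B_b)$. Assertion (ii) follows from
(\ref{3}) and (\ref{4}). To prove (iii), we write
$$
A^j-(A_b)^j=\sum_{l<j}(A_b)^l(A-A_b)A^{j-1-l}.
$$
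By (P), the range of this operator is supported in $\{\gap_b\leq
r+2\rho\}$, with the same bound for all $j$. Thus, near any point
with $\diam p>(n-1)(r+2\rho)$, the function $A^j\psi$ coincides with
some $(A_b)^j\psi$, and so vanishes unless the point is within $\rho$
of $\supp\psi$. The other points of $\supp A^j\psi$ form a bounded
set because $\bP$ is conserved. For $c\neq\top$, the operator $A_c$
is a function of $(H_c,\bP)$ by Lemma~2 and displaces supports by at
most $\rho$. Hence $A$ is confining. Approximating $f$ by polynomials
on a bounded part of the joint spectrum, we see that the range of
$f(A,\bP)-f(A_b,\bP)$ is also supported in $\{\gap_b\leq r+2\rho\}$.
The same argument applies to $\bar f$, which proves the lemma.

\section{Construction of the many-particle dynamics}

We shall use the Wigner form of massive representations,
see~\cite{BT,NW,F}. Let $M>0$ be a self-adjoint operator on a Hilbert
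space $\cal K$ which commutes with a unitary representation of the
rotation group. Put $\bX=i\nabla_\bP$ on $L^2(\R^3;{\cal K})$. This
space carries a representation of the Poincar\'e group with the
natural action of the Euclidean group and with
\begin{equation}
H=\sqrt{M^2+\bP^2},\qquad
\bK=\tfrac12\{H,\bX\}+(H+M)^{-1}\,\bP\times(\bJ-\bX\times\bP),
\label{5}
\end{equation}
where the braces denote the anticommutator. Every representation with
positive energy and strictly positive mass has this form. Solving
(\ref{5}) for the Newton--Wigner operator $\bX$ gives
\begin{equation}
\bX=\bR-\tfrac12\bigl\{M^{-1}(H+M)^{-1},\,
\bP\times(\bJ-\bR\times\bP)\bigr\},\qquad
\bR=\tfrac12\{H^{-1},\bK\}.
\label{6}
\end{equation}
The components of $\bX$ commute with each other and with $M$, and
$e^{i\bk\cdot\bX}$ belongs to the von Neumann algebra generated by
the representation.

{\bf Theorem 1.} {\it Let $\delta_\ell\in\G$, $\ell=0,2,4,\ldots$, be
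real functions supported in $(2,\infty)$, only finitely many of which
are nonzero. There is an infinite admissible sequence $U_n$ with the
following property. The wave operators
$\Omega_\pm=\lim_{t\to\pm\infty}e^{itH_2}e^{-itH_2^0}$, where $H_2^0$
is the free two-particle Hamiltonian, exist and are unitary, and
$\Omega_+^*\Omega_-$ acts in the partial wave $\ell$ as
multiplication by $e^{2i\delta_\ell(M_0)}$.}

The proof occupies the rest of this section. Suppose that $n\geq2$
and that $U_1,\ldots,U_{n-1}$ have been constructed. The operators
\begin{equation}
H'=\sum_{|C|<n}H^C,\qquad \bK'=\sum_{|C|<n}\bK^C
\label{7}
\end{equation}
are lifts, with $H'_b=H_b$ and $\bK'_b=\bK_b$. They satisfy
$[K'_j,P_k]=i\delta_{jk}H'$, since this relation holds term by term.
In general they violate the remaining commutation relations involving
$\bK'$. We shall repair these by adding connected terms.

We first make the mass positive. For $n=2$ the operators (\ref{7})
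are free and nothing is needed. For $n\geq3$ the mass of each $U_b$
is at least $3$. Choose a regular function $\sigma\geq4$ with
$\sigma(u)=u$ for $u\geq9$. By Lemma~3, the operator
$$
Z=\sqrt{\sigma(H'^2-\bP^2)+\bP^2}-H'
$$
is connected and of finite width. We add $Z$ to $H'$ and
$\frac12\{n^{-1}\sum_i{\bf x}_i,Z\}$ to $\bK'$, keeping the same
notation. All the properties just listed are preserved, and now
$H'>0$ and $M'=\sqrt{H'^2-\bP^2}\geq2$.

Define $\bX'$ by (\ref{6}) with $H',M',\bK'$ in place of $H,M,\bK$.
By Lemma~3, $M'$ and $\bX'$ are lifts, and their components $M'_b$
and $\bX'_b$ are the mass $M_b$ and the Newton--Wigner operator
$\bX_b$ of $U_b$. The operator $\bX'$ is symmetric and of first order
in $x$. We have $[R'_j,P_k]=i\delta_{jk}$, so that
$\bJ-\bR'\times\bP$ commutes with $\bP$ and
$[X'_j,P_k]=i\delta_{jk}$. By the Jacobi identity and Lemma~3(ii),
\begin{equation}
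[X'_j,X'_k]\ \mbox{ and }\ [X'_j,M']\ \mbox{ belong to }\fA^\top
\mbox{ and have finite width.}
\label{8}
\end{equation}
In the coordinates $\bP$ and $\kappa=(\bp_i-\bP/n)_i\in N_\top$, we
can write $\bX'=i\nabla_\bP+\bY(\bP)$, where $\bY(\bP)$ acts on
${\cal K}=L^2(N_\top)$ and is of first order in $\partial_\kappa$.
Thus $\bX'$ is a connection over the space of total momenta, and its
curvature is a connected operator.

{\bf Lemma 4.} {\it There is a unique family of unitary operators
$L(\bP)$ on $\cal K$ such that $L(0)=1$ and $\bP\cdot(i\nabla_\bP
L+\bY L)=0$ on $\G$. The operator $L$ on $L^2(\R^3;{\cal K})$ and its
inverse act continuously on $\G$ and commute with rotations,
permutations and $\Theta$. There is a constant $D$, independent of
$\bP$, such that $L(\bP)$ takes functions supported in
$\{\diam(0,\kappa)\leq\Delta\}$ to functions supported in
$\{\diam(\bP,\kappa)\leq\Delta+D\}$. The same holds for $L(\bP)^*$
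with the two fibers interchanged.}

{\bf Proof.} Consider the parallel transport along a segment,
\begin{equation}
\dot\psi=i\,\bk\cdot\bY(\bP_0+t\bk)\,\psi,\qquad0\leq t\leq1,
\label{9}
\end{equation}
with $\bP_0,\bk$ in a bounded set and $\psi(0)\in\G$. Replace $\bY$
by $\chi\bY\chi$, where $\chi(\kappa)\in\G$ is real and equals $1$ on
a large ball. We apply Lemma~1(ii), treating $\bP_0,\bk$ as
additional variables. The modified equation then has a compactly
supported solution which is regular in all these variables. We show
that the cutoff can be removed.

Fix $\bk$, multiply the solution by a bump function of $\bP_0$, and
regard the result as a function $\Psi(t)$ of $\bP=\bP_0+t\bk$ and
$\kappa$. Let $\Psi(0)$ be supported in $\{\diam\leq\Delta\}$. We
have $\dot\Psi=i\bk\cdot\bX_\chi\Psi$ with
$\bX_\chi=i\nabla_\bP+\chi\bY\chi$, and hence
$$
\Psi(t)-e^{it\bk\cdot\bX_b}\Psi(0)=i\int_0^t
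e^{i(t-t')\bk\cdot\bX_b}\,\bk\cdot(\bX_\chi-\bX_b)\Psi(t')\,\di t'.
$$
The function $(\bX'-\bX_b)\Psi$ is supported in $\{\gap_b\leq r\}$.
Since $\bY$ is properly supported, $(\bX_\chi-\bX')\Psi$ is supported
in $\{\diam\geq R\}$, where $R$ can be made arbitrarily large by
enlarging the ball. By (P) and (\ref{3}), $\Psi(t)$ vanishes for
$$
\Delta_1<\diam<R-2\rho,\qquad
\Delta_1=\max\{\Delta+2\rho,\ (n-1)(r+2\rho)\}.
$$
For large $R$, the kernel of $\bY$ does not connect the two sides of
this layer. The part of $\Psi(t)$ supported in
$\{\diam\leq\Delta_1\}$ then solves the equation without the cutoff,
and it has the given initial value.

Thus (\ref{9}) has regular solutions with the asserted support.
Because $\bY$ is symmetric, their norm is conserved and they are
unique. We let $L(\bP)$ be the transport from $0$ to $\bP$, and its
inverse is the transport along the reversed segment. Uniqueness gives
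the symmetry properties, since $\bX'$ is a permutation invariant
vector operator which changes sign under $\Theta$. This proves the
lemma.

Let ${\cal C}$ be the class of regular kernels
$c(\bP,\kappa,\kappa')$ for which $\kappa,\kappa'$ range over a
compact set independent of $\bP$. By Lemma~4, conjugation with $L$
identifies ${\cal C}$ with the elements of $\fA^\top$ of finite
width. The class ${\cal C}$ is stable under multiplication by $\bP$
and under the operations $c\to\int_0^1t^jc(t\bP)\,\di t$. Write
$L^*\bX'L=i\nabla_\bP+\bB(\bP)$ and $\tilde M(\bP)=L^*M'L$. By
Lemma~4 we have $\bP\cdot\bB=0$, so we are in the radial
(Fock--Schwinger) gauge. Therefore
\begin{align*}
\sum_jP_j\,L^*[X'_j,X'_k]L&=i(\bP\cdot\nabla_\bP+1)B_k,\\
\sum_jP_j\,L^*[X'_j,M']L&=i\,\bP\cdot\nabla_\bP\tilde M.
\end{align*}
Integrating along rays and using (\ref{8}), we find that $\bB$ and
$\tilde M(\bP)-M'(0)$ belong to $\cal C$. Here $M'(0)\geq2$ is the
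restriction of $M'$ to the fiber $\bP=0$.

Put $M_*=M'(0)+V$. For $n\geq3$ we take $V=0$. For $n=2$ we shall
choose below a real symmetric kernel $V\in\G$, invariant under
rotations and permutations, with $M_*\geq2$. By what has just been
shown, the operators
$$
\bX=L\,i\nabla_\bP L^*,\qquad M=LM_*L^*
$$
differ from $\bX'$ and $M'$ by connected operators of finite width.
They are therefore lifts. In particular $M$ is confining, so $M_*$ is
essentially self-adjoint and $e^{itM_*}$ has a tame kernel. We define
$U_n$ as the Wigner representation with the mass operator $M_*$,
conjugated by $L$.

{\bf Lemma 5.} {\it The sequence $U_1,\ldots,U_n$ is admissible.}

{\bf Proof.} Property (d) is clear. The symmetry requirements in (a)
follow from Lemma~4 and the reality of $M_*$. The generators of $U_n$
are given by (\ref{5}). By Lemma~3 they are lifts, and their
components for a two-block partition $b$ are $H_b$ and $\bK_b$,
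because (\ref{5}) also holds in $U_b$. Hence they differ from
(\ref{7}) by connected operators of finite width. These we take as
$H^{(n)}$ and $\bK^{(n)}$, which proves (b).

Let $U^\mu(g)$ be the Wigner representation on $L^2(\R^3;{\cal K})$
with a numerical mass $\mu$. It acts by an analytic change of
variables and an analytic multiplier, and it commutes with $M_*$.
Given $\psi\in\G$, choose $\chi\in\G$, supported in $(1,\infty)$,
which equals $1$ on the $M_*$-spectrum of $\psi$. Then
$$
L^*U_n(g)L\,\psi=\frac1{2\pi}\int\di t\,e^{itM_*}
\int\di\mu\,e^{-it\mu}\chi(\mu)\,U^\mu(g)\psi.
$$
The function $\chi(\mu)U^\mu(g)\psi$ of $(\mu,\bP,\kappa)$ belongs to
$\G$. The inner integral therefore decreases in $\G$ faster than
every $\exp(-|t|^\gamma)$, $\gamma<1$. As $e^{itM_*}$ is tame and
confines supports, (a) follows.

It suffices to check (c) for time translations and boosts, since
every group element is a product of one of each and of Euclidean
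motions. Their generators are lifts. Duhamel's formula and (P) show
that $U_n(g)\psi=U_b(g)\psi$ in the region $\{\gap_b>r+2\rho\}$. The
same holds for $g^{-1}$. By (\ref{3}), this gives (c) for all matrix
elements $\langle\phi,U_n(g)\psi\rangle$, except when both $\phi$ and
$\psi$ are supported in a fixed set $\{\diam\leq\Delta\}$. By
Lemma~4, $L^*$ maps such functions to functions with $\kappa$ in a
fixed compact set. Their mass spectrum thus lies in a fixed interval
$[2,M_1]$, whatever their total momentum. By (\ref{4}), the spectrum
of the velocity operator $v=\bP/M$ on such a vector lies within a
fixed distance of the particle momenta in its support. Since
$U_n(a,\Lambda)$ transforms the velocity spectrum by $\Lambda$, the
remaining matrix elements also vanish when $\supp\phi$ is far enough
from $\Lambda\supp\psi$. This proves the lemma.

It remains to choose $V$ for $n=2$. In this case $L$ is the usual
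transformation to the center-of-mass variables, and $M'(0)$ is the
free mass $M_0$. We decompose $\cal K$ into partial waves and use
$\mu=M_0$ as the radial variable. Let $T=i\partial/\partial\mu$, and
let $\eta$ be a smooth odd real function equal to $1$ on
$[1,\infty)$. Let $\chi\in\G$ be real, supported in $(2,\infty)$, and
equal to $1$ on the supports of all the $\delta_\ell$. Define $A$ in
the partial wave $\ell$ by
$$
A=\tfrac12\bigl(\delta_\ell\,\eta(T)\,\chi+
\chi\,\eta(T)\,\delta_\ell\bigr),
$$
with $\delta_\ell=0$ for odd $\ell$, and put $M_*=e^{iA}M_0e^{-iA}$.
Then $M_*\geq2$, and $M_*$ is real because $\Theta A\Theta=-A$. The
operator $A$ is regular in the variable $\mu$. Since
$[\eta(T),\mu]=i\eta'(T)$, the kernel of $[A,M_0]$ is in $\G$. By
Lemma~1(i), so is the kernel of
$$
V=i\int_0^1e^{itA}[A,M_0]e^{-itA}\,\di t.
$$
Let $h=\sqrt{\mu^2+\bP^2}$. Since $\partial h/\partial\mu>0$, the
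nonstationary phase method shows that $e^{ith}\eta(T)e^{-ith}$ tends
strongly to $\pm1$ as $t\to\pm\infty$ on functions supported in
$\supp\chi$. Hence $e^{ith}Ae^{-ith}\to\pm\delta_\ell$, and
$$
L^*\Omega_\pm L=e^{iA}\lim_{t\to\pm\infty}e^{ith}e^{-iA}e^{-ith}
=e^{iA}e^{\mp i\delta_\ell}.
$$
This completes the proof of Theorem~1.

\section{Covariant Wick series}

We restrict the representations $U_n$ to the spaces ${\cal H}_n$ of
symmetric functions. Their direct sum, together with the trivial
representation on the vacuum $\Psi_0$, is a representation $U$ on the
Bose Fock space. Let $\cal D$ be the space of finite-particle vectors
with wave functions in $\G$. A {\it Wick series} will mean a series
(\ref{1}) in which every $F_k$ is regular and of finite width. It
defines a sesquilinear form on $\cal D$, to which only finitely many
terms contribute for any pair of vectors.

By (b), the generators $H$ and $\bK$ are normal ordered series whose
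kernels are $H^{(j)}/j!$ and $\bK^{(j)}/j!$. If $G$ is one of them
and $\Phi$ is a Wick series, then $[G,\Phi]$ is again a Wick series.
Indeed, only terms with at least one contraction survive in the
commutator. The integration over a contracted momentum removes the
delta function in $G^{(j)}$ or its derivative, the remaining
integrations run over compact sets, and the widths add. The $k$th
kernel of $[G,\Phi]$ is
\begin{equation}
G_{k+1}F_k-F_kG_k+\mbox{ terms linear in }F_0,\ldots,F_{k-1}.
\label{10}
\end{equation}
By (a) and (c), the map $F\to U_{k+1}(g)FU_k(g)^{-1}$ preserves
regularity. It increases the width by an amount bounded independently
of $g$.

{\bf Lemma 6.} {\it There is a Wick series $\Phi$ with real kernels
and $F_0=(2\pi)^{-3/2}(2\omega)^{-1/2}$ such that
$U(\Lambda)\Phi U(\Lambda)^{-1}=\Phi$ for all $\Lambda$ in the
restricted Lorentz group.}

{\bf Proof.} The first term is invariant as a map from ${\cal H}_0$.
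Suppose that the sum $\Phi'$ of the terms with indices less than $k$
is invariant on the sectors with less than $k$ particles. Its kernels
are then rotation invariant, and the kernels of $[\bK,\Phi']$ with
indices less than $k$ vanish. Hence the restriction of $[\bK,\Phi']$
to ${\cal H}_k$ is a single regular kernel of finite width.
Integrating along a boost, we see that the restriction $c(\Lambda)$
of $U(\Lambda)\Phi'U(\Lambda)^{-1}-\Phi'$ to ${\cal H}_k$ is a
regular kernel. It depends continuously on $\Lambda$, and its width
is bounded uniformly in $\Lambda$.

We now average over the Lorentz group, using that it acts properly on
$\Hy$. Choose a real $\chi\in\G$ on $\Hy$ with
$\int\chi(\Lambda^{-1}u)\,\di\Lambda=1$ for all $u\in\Hy$. Let $v$ be
the velocity operator on ${\cal H}_{k+1}$. We define the $k$th term
of $\Phi$ by requiring its restriction to ${\cal H}_k$ to be
$$
\int\chi(\Lambda^{-1}v)\,c(\Lambda)\,\di\Lambda.
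$$
The operators $\chi(\Lambda^{-1}v)$ belong to $\fA$ by Lemma~2 and
displace supports by at most $\rho_{k+1}$. When $p$ is in a compact
set, the velocity is bounded, so only a compact set of $\Lambda$
contributes. The new kernel is therefore regular and of finite width,
and it is real by (a). On ${\cal H}_k$ the corrected series equals
$\int U(\Lambda)\chi(v)\Phi'U(\Lambda)^{-1}\di\Lambda$, which is
invariant. The lower sectors are unchanged, and the lemma follows by
induction.

We define the field, as a form on $\cal D$, by
\begin{equation}
\varphi(x)=U(x)(\Phi+\Phi^*)U(x)^{-1},\qquad U(x)=e^{iP\cdot x}.
\label{11}
\end{equation}
It is a Hermitian scalar field, and
$\Theta\varphi(x)\Theta=\varphi(-x)$. Put $\hat f(q)=\int
f(x)e^{iq\cdot x}\di x$, and recall that $S^0$ is the space of test
functions with $\hat f\in C_0^\infty$.

{\bf Lemma 7.} {\it For $f\in S^0$, the creation part of $\varphi(f)$
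is a series of the form $(\ref{1})$ with smooth kernels $F^f_k$. They
depend continuously on $f$, and their widths are bounded
independently of $f$. We have $F_0^f=F_0\hat f|_\Hy$, and $F^f_k$
vanishes unless $\sum\bp_i-\sum\bp'_j$ is the spatial part of a point
of $\supp\hat f$. If $\hat f\in\G$, then the kernels are regular and
$\varphi(f)$ maps $\cal D$ into itself.}

{\bf Proof.} By (\ref{10}), the kernels of $e^{itH}\Phi e^{-itH}$
obey a triangular system of equations
$$
\dot F_k(t)=i\bigl(H_{k+1}F_k(t)-F_k(t)H_k\bigr)+E_k(t),
$$
where $E_k(t)$ is obtained by contracting
$F_0(t),\ldots,F_{k-1}(t)$ with fixed kernels. Induction on $k$,
Duhamel's formula, Lemma~2 and (c) show that $F_k(t)$ is tame and
that its width is bounded uniformly in $t$. Spatial translations act
freely, and so
$$
F^f_k(p;p')=\int\di t\,F_k(t;p;p')\int\di{\bf x}\,f(t,{\bf x})\,
e^{-i{\bf x}\cdot(\sum\bp_i-\sum\bp'_j)}.
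$$
The inner integral decreases rapidly in $t$, together with its
derivatives. If $\hat f\in\G$, it decreases in $\G$ faster than every
$\exp(-|t|^\gamma)$, $\gamma<1$. This gives the statements about the
kernels. Finally, $F_0^f$ has compact support, and for $k\geq1$ a
kernel of finite width is properly supported. Hence both parts of
$\varphi(f)$ preserve $\cal D$, which proves the lemma.

\section{Proof of almost locality and of nontrivial scattering}

We can now state the main result. The translate $f(\cdot-a)$ of a
test function is denoted by $f_a$.

{\bf Theorem 2.} {\it Let the functions $\delta_\ell$ be as in
Theorem~$1$. The Hermitian scalar field $(\ref{11})$ in
four-dimensional space-time, restricted to the closed subspace that
it generates from the vacuum, has the following properties.

{\rm (i)} It extends to a tempered field which satisfies all Wightman
axioms except locality. The vacuum is the only translation invariant
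state, and the energy-momentum spectrum lies in
$\{0\}\cup\Hy\cup\{p^2\geq4,\ p^0>0\}$. The field is PCT-invariant
and weakly local.

{\rm (ii)} Let $\hat f,\hat g\in\G$, $\Psi\in\cal D$, $\gamma<1$ and
$\epsilon<1$. Then
\begin{equation}
\|[\varphi(f),\varphi(g_a)]\Psi\|\leq C\exp(-|a|^\gamma)\qquad
\mbox{for }\ |a^0|\leq\epsilon|\ba|.
\label{12}
\end{equation}
If $\hat f_1,\ldots,\hat f_n\in\G$, then the truncated vacuum
expectation values satisfy
\begin{equation}
|{\cal W}^T_n(f_{1,\ba_1},\ldots,f_{n,\ba_n})|\leq
C\exp\bigl(-\max_{i,j}|\ba_i-\ba_j|^\gamma\bigr)
\label{13}
\end{equation}
for all spatial translations $\ba_i$. For arbitrary $f_i\in S^0$ they
decrease faster than every power of $\max|\ba_i-\ba_j|$.

{\rm (iii)} The Haag--Ruelle scattering states exist for any number
of particles. The incoming and the outgoing two-particle states both
span ${\cal H}_2$, and the $S$-matrix acts on them in the partial
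wave $\ell$ as multiplication by $e^{2i\delta_\ell(\sqrt{P^2})}$.}

{\bf Proof.} By Lemma~7 and Wick's theorem, the $n$-point function is
a finite sum over graphs with the vertices $1,\ldots,n$. Each vertex
carries one of the kernels for $f_i$ or $\bar f_i$, and each line
carries an integrated momentum in $\Hy$. The truncated function is
the sum over the connected graphs. The last vertex acts on the
vacuum, so its kernel is $F_0^{f_n}$. All the kernels have finite
width. It follows that
\begin{equation}
\begin{array}{l}
\mbox{if $\supp\hat f_n$ lies in a given compact set, then all line
momenta}\\
\mbox{of a connected graph lie in a fixed compact set.}
\end{array}
\label{14}
\end{equation}

We first prove (ii). The translations $\ba_i$ multiply the integrand
of a graph by $\prod_l\exp(\pm i\bp_l\cdot(\ba_{i(l)}-\ba_{j(l)}))$,
where the line $l$ joins the vertices $i(l)$ and $j(l)$. By
(\ref{14}), the contribution of a connected graph is thus the Fourier
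transform of a function in $\G$, or in $C_0^\infty$ if $f_i\in S^0$.
By connectedness, it is evaluated at a point whose norm is at least
$\max|\ba_i-\ba_j|/n$. This gives (\ref{13}), since $\gamma<1$ is
arbitrary, and also the assertion about $S^0$.

In the Wick expansion of $[\varphi(f),\varphi(g_\ba)]\Psi$, only
those terms survive that contain a contraction between the two
fields. The momentum $\bp$ of such a contraction is integrated with
the factor $e^{\pm i\bp\cdot\ba}$. Apart from the phases produced by
the translation, the integrand belongs to $\G$ as a function of all
its variables. This proves (\ref{12}) for $a^0=0$, uniformly for
$\hat f,\hat g,\Psi$ in bounded sets. A vector with
$|a^0|\leq\epsilon|\ba|$ is made purely spatial by a Lorentz
transformation from a compact set. The general case therefore follows
from covariance and (a).

Next we prove temperedness by a boost argument, as
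in~\cite[Lemma~1]{S1}. By Lemma~7, the Fourier transform of ${\cal
W}_n^T$ is a distribution in the momenta $q_1,\ldots,q_n$. It is
Lorentz invariant, since $\G$ is dense in $C_0^\infty$, and its
support $\Sigma$ lies in $\{q_n\in\Hy\}$. If $q_n$ is restricted to a
compact set, then the spatial momenta ${\bf q}_i$ are bounded on
$\Sigma$ by (\ref{14}) and Lemma~7. Applying this bound after a fixed
small boost, we see that the energies are bounded as well. Now cover
$\Hy$ by unit balls and take a subordinate partition of unity. The
piece of $\Sigma$ over each ball is carried into one fixed compact
set by a boost whose norm is $O(|q_n|)$. On this set the distribution
has finite order. The number of balls that meet $\{|q_n|\leq R\}$
grows polynomially in $R$. Hence ${\cal W}_n^T$ is tempered, and so
are the full vacuum expectation values.

Positivity, invariance and the spectral condition extend by
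continuity to the Schwartz space. The reconstruction
theorem~\cite{SW}, whose proof does not need locality, gives the
extension of the field. The statements about the vacuum and the
spectrum follow from (d). The antiunitary $\Theta$ is a PCT operator,
and weak locality follows from it by Jost's theorem~\cite{SW}. This
proves (i).

The existence proof for the scattering states uses locality only
through the rapid decrease of the truncated functions, see
\cite{H,Ru} and the recent account~\cite{HPR}. It therefore applies
here. To identify the two-particle states, let $\hat f_1,\hat
f_2\in\G$ be supported in small neighbourhoods of distinct points of
$\Hy$. Put $\psi_j=\varphi(f_j)\Psi_0$. The Haag--Ruelle operators
are
$$
A_j(t)=e^{itH}\varphi(f_j^t)e^{-itH},\qquad
\hat f_j^t(q)=e^{-it\omega({\bf q})}\hat f_j(q).
$$
The annihilation part of $A_1(t)$ vanishes on $\psi_2$ because its
energy transfer is positive. By Lemma~7,
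$$
A_1(t)A_2(t)\Psi_0=e^{itH_2}\bigl(e^{-itH_2^0}
a^*(\psi_1)a^*(\psi_2)\Psi_0+\xi_t\bigr),
$$
where the wave function of $\xi_t$ is, up to a constant factor,
$$
\int F_1^{f_1}(\bp_0,\bp_1;\bp')\,
e^{-it\omega(\bp_0+\bp_1-\bp')-it\omega(\bp')}\,\psi_2(\bp')\,\di\bp'.
$$
The integrand has compact support in all variables. The gradient of
the phase with respect to $\bp'$ is $t$ times the difference of two
velocities that belong to disjoint compact sets. Hence
$\|\xi_t\|\to0$, and the scattering states are
$\Omega_\pm a^*(\psi_1)a^*(\psi_2)\Psi_0$. The vectors
$a^*(\psi_1)a^*(\psi_2)\Psi_0$ of this kind are total in ${\cal
H}_2$, so (iii) follows from Theorem~1. This completes the proof.

\section{Concluding remarks}

Theorem~2 shows that positivity, Poincar\'e covariance, the spectral
condition, temperedness and PCT symmetry are compatible with
interaction in four dimensions, even when the commutators decrease
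almost exponentially. It also shows that several rigidity theorems of
local field theory fail for every exponent $\gamma<1$. The field
(\ref{11}) has the two-point function of the free field and yet
scatters, in contrast to the Jost--Schroer theorem~\cite{SW}. There
is no particle production, in contrast to the theorem of
Aks~\cite{A}. The amplitude vanishes at high energies without
vanishing identically, so it obeys no dispersion relation.

Two problems are left open. We have proved asymptotic completeness
only in the two-particle sector, and we have not excluded bound
states of three or more particles. Also, the fields constructed here
are not local when $S\neq1$, by the Jost--Schroer theorem, and the
compact supports used throughout prevent the method from giving an
exponential decrease. The existence of an interacting
four-dimensional field that commutes asymptotically in the sense
of~\cite{SS} is not settled by our result.

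\end{document}
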